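\documentclass[10pt]{amsart}

\usepackage{amssymb, amsmath, amsthm, amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\Zb}{\breve{\mathbb{Z}}_p}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\Kn}{\mathbf{K}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
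\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\smsh}{\wedge}
\newcommand{\Sdet}{S\langle\det\rangle}
\newcommand{\Gl}{\mathrm{Gl}}
\newcommand{\longr}{\longrightarrow}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Lie}{Lie}

\title[Dualizable spectra with arbitrary monodromy]
{Constructing dualizable $K(n)$-local spectra with arbitrary monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Morava module of a dualizable $K(n)$-local spectrum has an algebraic
monodromy group. This group is commutative at height one and for invertible
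spectra, and it is finite for $\pi$-finite spaces. We show that, at every prime
and every height $n\geq 2$, every connected linear algebraic group over $\Q_p$
is a quotient of the identity component of such a monodromy group. In
particular, the dualizable category is not generated by invertible spectra,
Tate twists, $\pi$-finite spaces and any family of objects of bounded rank.
The examples are Thom spectra over $B(\Z/p)^2$ twisted by $p$-adic local systems
on Fermat curves. To make them exist at small primes, we prove that
realizability of an action on Morava $E$-homology is, under a condition on
weights, preserved by small $p$-adic perturbations.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a height $n$. We write $\Kn=K(n)$ for Morava $K$-theory,
$\E=E_n$ for the Lubin--Tate theory of the Honda formal group over
$k=\F_{p^n}$, and $\G=\Sn\rtimes\Gal(k/\F_p)$ for the Morava stabilizer group.
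Smash products are $\Kn$-localized. Thus $\E_*X=\pi_*(\E\smsh X)$ is the Morava
module of $X$, an $\E_*$-module with a semilinear action of $\G$.

Our subject is the category $\cD$ of dualizable $\Kn$-local spectra. By
\cite[Thm.~8.6]{HS}, these are the local spectra with finitely generated Morava
module. Two parts of its structure are now known to be small. The first is the
group of invertible Morava modules, which was computed by Barthel, Schlank,
Stapleton and Weinstein \cite{BSSW}: up to finite index, it is topologically
generated by the Morava modules of $S^2$ and of the determinant sphere $\Sdet$.
The second is the set of thick tensor ideals. Barthel, Heard and Naumann
\cite{BHN} reduced the conjecture of Hovey and Strickland on these ideals to a
conjecture of Chai, and the recent papers \cite{Ma,OAI} show that there are
exactly $n+2$ of them.

One would next like to know the objects of $\cD$. Beyond the invertible ones,
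there are two standard sources. Barthel, Beaudry, Goerss and Stojanoska
\cite{BBGS}, following Hopkins, build $\Sdet$ as $(\E\smsh S(1))^{h\G}$, where
$S(1)$ is a $p$-complete sphere with an action of $\G$. Their construction
applies as well to a $p$-complete finite spectrum $W$ with a continuous action,
and we call $(\E\smsh W)^{h\G}$ a \emph{Tate twist}. The other source is the
$\pi$-finite spaces, along with the Thom spectra over them. Hovey and Strickland
found that the invertible spectra do not generate $\cD$ even at height one
\cite[\S 15.1]{HS}. It is natural to ask whether these larger families do, or
at least whether all of $\cD$ is governed by a group not much bigger than $\G$.

To make this precise, let $F$ be the fraction field of $\E_0$. For $X\in\cD$,
the vector space
\[
V(X)=(\E_0X\oplus\E_1X)\otimes_{\E_0}F
\]
has a semilinear action of $\G$. The \emph{monodromy group} $\Mon(X)$ is the
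algebraic subgroup of $\Gl(V(X))$ which preserves all $\G$-stable subspaces of
all tensor constructions on $V(X)$; see Definition~\ref{def:mon}. For example,
$\Mon(\Sdet)$ is the multiplicative group. The monodromy group of a Tate twist
has semisimple part of dimension less than $n^2$. That of a $\pi$-finite space is
finite, by the character theory of \cite{HKR,Lurie}. At height one, every
monodromy group is commutative. Our main result says that no restriction of this
kind holds in general once $n\geq2$.

\begin{mainthm}
Let $p$ be any prime, let $n\geq 2$, and let $H$ be a connected linear algebraic
group over $\Q_p$. There is a dualizable $\Kn$-local spectrum $X$, with $\E_*X$
free and in even degrees, such that the identity component $\Mon(X)^\circ$
surjects onto $H$ after an extension of scalars.

Moreover, there is a dualizable spectrum $X'$ with $\Mon(X')^\circ$ commutative
such that, for any given $j\geq2$, we may choose $X$ with
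$X\smsh S/p^{2j}\simeq X'\smsh S/p^{2j}$.
\end{mainthm}

So the exceptional group of type $E_8$, for instance, already appears in
$K(2)$-local homotopy theory at the prime $2$. The question of generation also
has a negative answer (Corollary~\ref{cor:generation}). Start with the Tate
twists, the complex Thom spectra over $\pi$-finite spaces, the $p$-torsion
dualizable spectra, and all spectra whose Morava $K$-theory has dimension at
most some fixed number. Their closure under cofibers, retracts, duals and smash
products is a proper subcategory of $\cD$.

The construction is modeled on the Tate twist, with a different group doing the
twisting. Blow up the origin in the square of the formal group, and take a
suitable abelian cover of degree prime to $p$. The closed fiber of the result is
a Fermat curve, on which the strict stabilizer group acts trivially. Every
\'etale local system on this curve therefore extends to an equivariant vector
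bundle. The pro-$p$ fundamental group of the curve is free, so there are many
such local systems. The trivial one gives the $\E$-cohomology of a wedge of Thom
spectra, and we realize the others by deforming those Thom spectra. No sparseness
is needed, which is why the theorem holds at all primes.

Several ideas are borrowed. The passage from \'etale local systems to vector
bundles is that of Katz \cite[\S4]{Katz} and Lange and Stuhler \cite{LS}. Making
modules over a surface singularity from bundles on its exceptional curve goes
back at least to Kahn \cite{Kahn}. Equivariant bundles on Lubin--Tate space
coming from the Drinfeld tower were studied by Kohlhaase \cite{Koh}. On the
topological side, realization by obstruction theory is familiar at large primes;
see \cite{Pst} for the invertible case. What replaces sparseness here is
Burklund's tower of Moore ring spectra \cite{Bur}.

We should also say what is not proved. The theorem does not classify dualizable
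spectra, and it produces $H$ only as a quotient. The monodromy group depends
only on the rationalized Morava module, so it carries no information about
exotic invertible spectra, such as the exotic factor of the Gross--Hopkins dual.

\section{Congruent actions and their realization}\label{sec:realization}

We use \cite{HS} as our reference for the $\Kn$-local category and \cite{DH} for
homotopy fixed points. Throughout, $q=p^2$ and $U\subseteq\Sn$ is the open
subgroup of elements congruent to $1$ modulo $q$. This is a torsion-free pro-$p$
analytic group of dimension $n^2$, so it has cohomological dimension $n^2$. The
element $\psi=1+q$ of $U$ is central and acts trivially on $\E_0$. All group
cohomology is continuous.

\begin{defn}
A \emph{twisted $U$-module} is a finitely generated free $\E_0$-module $M$ with a
continuous semilinear action of $U$. Two twisted $U$-modules are
\emph{congruent modulo $q^c$} if their reductions modulo $q^c$ are equivariantly
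isomorphic. We call $M$ \emph{nonresonant} if $\psi-1$ is invertible on
\[
\End_{\E_0}(M)\otimes_{\E_0}\E_t[1/p]
\]
for every even $t>0$.
\end{defn}

Nonresonance gives a bound on the obstruction groups that is uniform in a
neighborhood of the module.

\begin{lem}\label{lem:exponent}
Let $M_0$ be a nonresonant twisted $U$-module. There is an integer $e\geq1$ such
that, for every twisted $U$-module $M$ congruent to $M_0$ modulo $q^{e+1}$,
\[
q^eH^*(U,\End(M)\otimes\E_t)=0\qquad\text{for } 0<t\leq n^2.
\]
\end{lem}

\begin{proof}
We may assume $t$ is even. Let $T_0$ and $T$ be the $\E_0$-linear operators
$\psi-1$ on $\End(M_0)\otimes\E_t$ and $\End(M)\otimes\E_t$. Choose $e$ so that
$q^eT_0^{-1}$ is integral for each of the finitely many $t$ in question. Lift the
congruence to an identification of the underlying modules. Then $T\equiv T_0$
modulo $q^{e+1}$, so $T_0^{-1}T\equiv1$ modulo $q$, and $q^eT^{-1}$ is integral.
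Since $\psi$ is central, both $T$ and $q^eT^{-1}$ are $U$-equivariant, and $T$
induces zero in cohomology. Hence so does $q^e$.
\end{proof}

\begin{rem}\label{rem:descent}
We recall the form of descent we will use. Let $\E^\bullet$ be the Amitsur
complex of $\E^{hU}\to\E$. Then $\pi_*\E^s\cong\Map^c(U^s,\E_*)$; see \cite{DH} and
\cite[Thm.~5.4.4]{Rognes}. The map $L_{\Kn}S^0\to\E$ is descendable
\cite[Prop.~10.10]{Mathew}, so its base change
\[
\E^{hU}\longr\E^{hU}\smsh\E\simeq\prod_{\G/U}\E
\]
is descendable. A choice of coset representatives factors this map through $\E$,
so $\E^{hU}\to\E$ is descendable too. By \cite[Prop.~3.22]{Mathew}, the
$\infty$-category of $\Kn$-local $\E^{hU}$-modules is the totalization of the
$\infty$-categories of $\Kn$-local $\E^\bullet$-modules.

We say that an $\E^{hU}$-module $X$ \emph{realizes} a twisted $U$-module $M$ if
there is an equivariant isomorphism
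$\pi_*(\E\smsh_{\E^{hU}}X)\cong M\otimes_{\E_0}\E_*$. In that case the product
decomposition above shows that $\E_0X$ is coinduced from $M$ and that $\E_1X=0$.
In particular, $\E_0X$ is finitely generated and free, $X$ is dualizable as a
$\Kn$-local spectrum, and $M$ is a $U$-equivariant quotient of $\E_0X$.
\end{rem}

Here is the result we need from this section.

\begin{thm}\label{thm:open}
Let $X_0$ be a dualizable spectrum such that $\E_1X_0=0$ and $M_0=\E_0X_0$ is a
nonresonant twisted $U$-module. For every $j\geq2$ there is an integer $c$ with
the following property. Every twisted $U$-module $M$ congruent to $M_0$ modulo
$q^c$ is realized by an $\E^{hU}$-module $X$ such that
\[
X\smsh S/q^j\simeq\E^{hU}\smsh X_0\smsh S/q^j.
\]
\end{thm}

\begin{proof}
Consider the cosimplicial associative ring spectrum
\[
\mathcal{A}^\bullet=\E^\bullet\smsh F(X_0,X_0),\qquad
\pi_t\mathcal{A}^s\cong\Map^c(U^s,\End(M_0)\otimes\E_t).
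\]
The space $B\Gl_1\mathcal{A}^s$ classifies $\E^s$-modules equivalent to
$\E^s\smsh X_0$. By Remark~\ref{rem:descent}, a point of
$\Tot B\Gl_1\mathcal{A}^\bullet$ gives an $\E^{hU}$-module. The image of the point
in $\Tot\tau_{\leq1}B\Gl_1\mathcal{A}^\bullet$ is a continuous cocycle
$U\to\Gl(M_0)$, and the module realizes the twist of $M_0$ by this cocycle.

The Moore spectrum $S/q$ has a unital multiplication. By \cite[Thm.~1.5]{Bur},
there is then a tower of $E_1$-ring spectra $\cdots\to S/q^3\to S/q^2$. For
$i\geq2$, let $B_i^\bullet$ be the fiber of
\[
B\Gl_1\mathcal{A}^\bullet\longr B\Gl_1(\mathcal{A}^\bullet\smsh S/q^i).
\]
The groups $\pi_*\mathcal{A}^s$ are torsion-free, $p$-complete and in even degrees.
It follows that $B_i^s$ is connected, with
\[
\pi_1B^s_i=1+q^i\pi_0\mathcal{A}^s,\qquad
\pi_{t+1}B_i^s=q^i\pi_t\mathcal{A}^s\quad(t\geq1).
\]
For $i'\leq i$, the map $B_i^\bullet\to B_{i'}^\bullet$ lies over
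$B\Gl_1\mathcal{A}^\bullet$, so it induces the inclusions on these groups.

Let $e$ be as in Lemma~\ref{lem:exponent} and set $c=j+en^2$. A module $M$
congruent to $M_0$ modulo $q^c$ is the twist of $M_0$ by a continuous cocycle with
values in $1+q^c\End(M_0)$. It thus defines a point of
$\Tot\tau_{\leq1}B_c^\bullet$. We will lift this point up the Postnikov tower,
lowering the subscript when necessary.

Suppose we have a point of $\Tot\tau_{\leq t}B_i^\bullet$, with $t\geq1$, whose
underlying cocycle is that of $M$. The obstruction to lifting it to
$\Tot\tau_{\leq t+1}B_i^\bullet$ lies in the cohomotopy group
$\pi^{t+2}\pi_{t+1}B_i^\bullet$, where the cosimplicial structure is twisted by the
cocycle. This obstruction is natural in the cosimplicial space \cite{Bous}, and
the group containing it is
\begin{equation}\label{eq:obstruction}
H^{t+2}(U,q^i\End(M)\otimes\E_t)\cong H^{t+2}(U,\End(M)\otimes\E_t).
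\end{equation}
Under this isomorphism, $B_i^\bullet\to B_{i-e}^\bullet$ induces multiplication by
$q^e$. If $t\leq n^2$, this is zero by Lemma~\ref{lem:exponent}, so the image of
our point lifts to $\Tot\tau_{\leq t+1}B_{i-e}^\bullet$.

After $n^2$ such steps we have a point of $\Tot\tau_{\leq n^2+1}B_j^\bullet$. From
here on the groups \eqref{eq:obstruction} vanish. Since $\Tot$ commutes with the
limit of the Postnikov tower, we obtain a point of $\Tot B_j^\bullet$. Its image in
$\Tot B\Gl_1\mathcal{A}^\bullet$ is a module $X$ realizing $M$. Its image in
$\Tot B\Gl_1(\mathcal{A}^\bullet\smsh S/q^j)$ is the base point. So $X\smsh S/q^j$
and $\E^{hU}\smsh X_0\smsh S/q^j$ have equivalent descent data, and are equivalent.
\end{proof}

\section{The Fermat curve and the twisted Thom spectra}\label{sec:construction}

We need a spectrum $X_0$ whose Morava module has many deformations. We first
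write down $X_0$, then identify its Morava module with sections of a line
bundle, and finally twist that line bundle. Fix an integer $m\geq3$ and let
$\ell=p^m-1$. Since $\ell$ is prime to $p$, a principal unit in any of the complete
local rings below has a unique principal $\ell$th root. Fractional powers always
refer to this root.

Choose a coordinate $z\in\widetilde\E^0(\mathbb{CP}^\infty)$. For $g\in U$, write
\[
g(z)=t_0(g)\,\theta_g(z)\,z,\qquad \theta_g(z)\in1+z\E_0[[z]].
\]
Here $t_0(g)$ is a principal unit of $\E_0$, and it describes the action of $g$ on
$\widetilde\E^0(S^2)=\E_2$. Let $\lambda_1$ and $\lambda_2$ be the two tautological
line bundles on $\mathbb{CP}^\infty\times\mathbb{CP}^\infty$, and let
$\lambda_0=\lambda_1\otimes\lambda_2$. Their Euler classes $z_0,z_1,z_2$ lie in
\[
P=\E^0(\mathbb{CP}^\infty\times\mathbb{CP}^\infty)=\E_0[[z_1,z_2]].
\]
We have $g(z_i)=\nu_i(g)z_i$, where $\nu_i(g)=t_0(g)\theta_g(z_i)$. Let
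$A=(\Z/p)^2$ and
\[
R=\E^0(BA)=P/([p](z_1),[p](z_2)).
\]
The $\E_0[1/p]$-algebra $R[1/p]$ is finite \'etale.

Let $\Delta$ be the set of triples $a=(a_0,a_1,a_2)$ with $0\leq a_i<\ell$ whose
sum $|a|$ is congruent to $-1$ modulo $\ell$. Thus $|a|$ is either $\ell-1$ or
$2\ell-1$. The group $\widetilde{KU}^0(BA)$ is a $\Z_p$-module by Atiyah's
completion theorem, so for $a\in\Delta$ there is a unique virtual bundle $\xi_a$
over $BA$ with
\[
\ell\,\xi_a=a_0(\lambda_0-1)+a_1(\lambda_1-1)+a_2(\lambda_2-1).
\]

\begin{defn}
Let $A'\subseteq A$ be the kernel of $\lambda_1$, and let $T_a$ be the cofiber of
the map of Thom spectra $(BA')^{\xi_a}\to BA^{\xi_a}$. Define
\[
Q=\bigvee_{a\in\Delta}F\big(\Sigma^{2(|a|+1)/\ell}\,T_a,\,L_{\Kn}S^0\big).
\]
\end{defn}

To describe its Morava module, let $N$ be the free $P$-module on symbols $e_a$,
for $a\in\Delta$, with semilinear action
\begin{equation}\label{eq:N}
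g(e_a)=\nu_0(g)^{a_0/\ell}\,\nu_1(g)^{a_1/\ell}\,\nu_2(g)^{a_2/\ell}\,e_a.
\end{equation}
Let $L$ be the twisted $U$-module of rank one given by the cocycle $t_0^{1/\ell}$.

\begin{prop}\label{prop:Q}
The spectrum $Q$ is dualizable, $\E_1Q=0$, and there is an isomorphism of twisted
$U$-modules
\[
\E_0Q\cong L\otimes_{\E_0}N\otimes_Pz_1R.
\]
Every finite direct sum of copies of this module is nonresonant.
\end{prop}

\begin{proof}
The coordinate $z$, divided by its restriction to $S^2$, is a complex orientation.
It gives multiplicative Thom classes $u_\xi$ of degree zero for virtual bundles
$\xi$ of rank zero. The quotient $g(u_\xi)/u_\xi$ is a principal unit which is
multiplicative in $\xi$, and it equals $\theta_g(z_i)$ when $\xi=\lambda_i-1$. By
uniqueness of $\ell$th roots, $g$ multiplies the Thom class of
$\Sigma^{2(|a|+1)/\ell}BA^{\xi_a}$ by
\begin{equation}\label{eq:cocycle}
t_0(g)^{(|a|+1)/\ell}\prod_i\theta_g(z_i)^{a_i/\ell}
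=t_0(g)^{1/\ell}\prod_i\nu_i(g)^{a_i/\ell}.
\end{equation}
Restriction to $BA'$ is the surjection $R\to R/z_1R$ of finitely generated free
$\E_0$-modules. So $\E^*T_a$ is even and free, and $\E^0T_a=z_1R\cdot u_{\xi_a}$.
By \cite[Thm.~8.6]{HS}, $L_{\Kn}T_a$ is dualizable, and the first statement
follows.

We have $\psi(z)=[b](z)$, where $b=t_0(\psi)$ is $1+q$ or its inverse, according
to one's conventions. So $\psi$ acts trivially on $R$. At a point of
$\Spec R[1/p]$, the function $\nu_i(\psi)=[b](z_i)/z_i$ takes the value $b$ if $z_i$
vanishes there, and the value $1$ otherwise. On the support of $z_1R[1/p]$ the
function $z_1$ is invertible, so at most one of the $z_i$ vanishes at any point.
By \eqref{eq:cocycle}, $\E_0Q[1/p]$ is a sum of eigenmodules for $\psi$ with
eigenvalues $b^x$, where $x\in\{1/\ell,2/\ell,\dots,1\}$. Since $\psi$ acts on
$\E_t$ by $b^{t/2}$, the eigenvalues we must consider are $b^{t/2+x-x'}$ with
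$|x-x'|<1$. For even $t>0$ the exponent is nonzero, so none of them is $1$.
\end{proof}

We now give the geometric description of $N$. Let $\fa=(z_1,z_2)\subseteq P$ and
write $z_0=\alpha z_1+\beta z_2$, with $\alpha$ and $\beta$ in $1+\fa$. The Rees
algebra of $\fa$ is $P[s_1,s_2]/(z_2s_1-z_1s_2)$, where $s_i$ denotes $z_i$ placed in
degree one. We put $s_0=\alpha s_1+\beta s_2$. Let $Z$ be the $\Proj$ of this
algebra, that is, the blow-up of $\Spec P$ along $\fa$. Adjoin to the Rees algebra
an $\ell$th root $y_i$ of each $s_i$, regrade so that the $y_i$ have degree one, and
set
\[
Y=\Proj P[y_0,y_1,y_2]\big/
\big(y_0^\ell-\alpha y_1^\ell-\beta y_2^\ell,\ z_2y_1^\ell-z_1y_2^\ell\big).
\]
The map $f\colon Y\to Z$ is finite and flat, so $Y$ is flat over $\Z_p$. The fiber
of $Y$ over the closed point of $\Spec P$ is the Fermat curve
\[
C\colon\ y_0^\ell=y_1^\ell+y_2^\ell
\]
over $k$. The formula $g(y_i)=\nu_i(g)^{1/\ell}y_i$ defines an action of $U$ on $Y$
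and on the line bundles $\cO_Y(i)$. The induced action on $C$ is trivial.

\begin{lem}\label{lem:sections}
There is an equivariant isomorphism $H^0(Y,\cO_Y(\ell-1))\cong N$, and the higher
cohomology of $\cO_Y(\ell-1)$ vanishes.
\end{lem}

\begin{proof}
The monomials $y^a$ with $0\leq a_i<\ell$ form a basis over the Rees algebra, so
\[
f_*\cO_Y(\ell-1)=\bigoplus_{|a|=\ell-1}\cO_Z\,y^a\ \oplus
\bigoplus_{|a|=2\ell-1}\cO_Z(-1)\,y^a.
\]
We have $R\Gamma(Z,\cO_Z)=P$. The invariant section $z_i/s_i$ of $\cO_Z(-1)$ cuts
out the exceptional divisor $\PP^1_{\E_0}$, on which $\cO(-1)$ has no cohomology. So
$R\Gamma(Z,\cO_Z(-1))$ is the free $P$-module on this section. The action on the
resulting basis is given by \eqref{eq:N}.
\end{proof}

Next come the local systems. Base $C$ at the rational point $o=[1:1:0]$. Let
$\Phi$ be the maximal pro-$p$ quotient of $\pi_1(C_{\bar k},o)$, so that
\[
\Pi=\Phi\rtimes\Gal(\bar k/k)
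\]
is a quotient of $\pi_1(C,o)$. We write $\Zb$ for the Witt vectors of $\bar k$ and
$\Qb=\Zb[1/p]$. The group $\Pi$ acts on these rings through the Galois group.

\begin{lem}\label{lem:prank}
We have $H^2(\Phi,\F_p)=0$ and $\dim H^1(\Phi,\F_p)\geq m-1$.
\end{lem}

\begin{proof}
By a theorem of Shafarevich \cite{Sha}, $\Phi$ is a free pro-$p$ group. Its rank
is the $p$-rank of $C$, that is, the dimension of the part of $H^1(C,\cO_C)$ on
which Frobenius is bijective. The group
$H^1(C,\cO_C)\cong H^2(\PP^2,\cO(-\ell))$ has a basis of monomials $y^{-a}$ with
$a_i\geq1$ and $|a|=\ell$. The $m$th iterate of Frobenius sends $y^{-a}$ to the
class of
\[
(y_0^\ell-y_1^\ell-y_2^\ell)^\ell\,y^{-(\ell+1)a}
=\sum_{|a'|=\ell}\pm\binom{\ell}{a'}\,y^{\ell a'-(\ell+1)a}.
\]
A term contributes only if all three exponents are negative. As $a_i<\ell$, this
forces $a_i'\leq a_i$, hence $a'=a$. So $y^{-a}$ is an eigenvector with eigenvalue
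$\pm\binom{\ell}{a}$. Every base $p$ digit of $\ell$ is $p-1$. By Lucas' theorem,
the eigenvalue is therefore nonzero for $a=(1,p^i,\ell-1-p^i)$ with
$1\leq i\leq m-1$.
\end{proof}

\begin{prop}\label{prop:rho}
Let $H\subseteq\Gl_r$ be a connected algebraic subgroup over $\Q_p$ of dimension
less than $m$, and let $c\geq1$. There is a continuous cocycle
\[
\rho\colon\Pi\longr H(\Qb)\cap\big(1+q^cM_r(\Zb)\big)
\]
whose restriction to $\Phi$, which is a homomorphism, has Zariski dense image in
$H_{\Qb}$.
\end{prop}

\begin{proof}
Let $\fh=\Lie H\cap M_r(\Z_p)$ and, for $i\geq2$, let
$H_i=H(\Qb)\cap(1+p^iM_r(\Zb))$. The logarithm is a bijection from $H_i$ to
$p^i\fh\otimes\Zb$. It identifies $H_i/H_{i+1}$ with $\fh\otimes\bar k$, and this
subgroup is central in $H_2/H_{i+1}$.

By Hilbert's Theorem~90 and the Hochschild--Serre spectral sequence,
\[
H^s(\Pi,\bar k)\otimes_k\bar k\cong H^s(\Phi,\F_p)\otimes\bar k.
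\]
Let $v_1,\dots,v_d$ be a basis of $\fh$. By Lemma~\ref{lem:prank}, there are
cocycles $\eta_1,\dots,\eta_d\colon\Pi\to\bar k$ whose restrictions to $\Phi$ are
linearly independent over $\bar k$. Then $\sum v_i\otimes\eta_i$ is a cocycle with
values in $H_{2c}/H_{2c+1}$, and its values on $\Phi$ span $\fh\otimes\bar k$.

The obstruction to lifting a cocycle from $H_{2c}/H_i$ to $H_{2c}/H_{i+1}$ lies in
$H^2(\Pi,\fh\otimes\bar k)$, which is zero. So we can lift successively to obtain
$\rho$. By Nakayama's lemma, the elements $\log\rho(\gamma)$ with $\gamma\in\Phi$
span $\fh\otimes\Qb$. They lie in the Lie algebra of the Zariski closure of
$\rho(\Phi)$. Since $H$ is connected, this closure is $H_{\Qb}$.
\end{proof}

Such a cocycle defines a vector bundle on $Y$, as follows. Let
$\mm_P\subseteq P$ be the maximal ideal and let $Y_i\subseteq Y$ be the subscheme
defined by $\mm_P^i$, so that $Y_1=C$. The pro-\'etale $\Pi$-cover
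$\widetilde C\to C$ extends uniquely to a cover $\widetilde Y_i\to Y_i$, and
$\widetilde Y_i$ is a scheme over $\Zb/p^i$. By Galois descent,
\[
\cV_i=\{\,s\in\cO_{\widetilde Y_i}^{\,r}\ |\ \rho(\gamma)\gamma(s)=s
\text{ for all }\gamma\in\Pi\,\}
\]
is a vector bundle of rank $r$ on $Y_i$. The group $U$ acts on $Y_i$ through a
finite quotient, and trivially on $C$. By topological invariance of the \'etale
site, this action lifts uniquely to an action on $\widetilde Y_i$ which is trivial
on $\widetilde C$. The lift is $\Zb$-linear and commutes with $\Pi$, so $U$ acts on
$\cV_i$. By Grothendieck's existence theorem, the $\cV_i$ are the restrictions of a
$U$-equivariant vector bundle $\cV_\rho$ on $Y$. The construction is compatible with
subrepresentations, sums, duals and tensor products. Since $\rho\equiv1$ modulo
$q^c$, there is an equivariant isomorphism $\cV_\rho/q^c\cong\cO_Y^r/q^c$.

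\begin{prop}\label{prop:Mrho}
Let $N_\rho=H^0(Y,\cV_\rho(\ell-1))$. Then
\[
M_\rho=L\otimes_{\E_0}N_\rho\otimes_Pz_1R
\]
is a twisted $U$-module congruent to $(\E_0Q)^r$ modulo $q^c$.
\end{prop}

\begin{proof}
As $Y$ is flat over $\Z_p$, there is an equivariant exact sequence
\[
0\longr\cV_\rho(\ell-1)\xrightarrow{\ q^c\ }\cV_\rho(\ell-1)\longr
\cO_Y(\ell-1)^r/q^c\longr0.
\]
By Lemma~\ref{lem:sections}, the last sheaf has global sections $N^r/q^c$ and no
higher cohomology. So the finitely generated $P$-module $H^1(Y,\cV_\rho(\ell-1))$ is
$q^c$-divisible, hence zero. It follows that $N_\rho/q^c\cong N^r/q^c$. Since $N_\rho$
is finitely generated and has no $p$-torsion, it is free over $P$. By the theorem on
formal functions, $N_\rho$ is the limit of the finite modules
$H^0(Y_i,\cV_i(\ell-1))$, so the action of $U$ is continuous. Now apply
Proposition~\ref{prop:Q}.
\end{proof}

We have reached the main definition.

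\begin{defn}[\textbf{Twisted Thom spectra}]\label{def:X}
Fix $j\geq2$ and a connected subgroup $H\subseteq\Gl_r$ of dimension less than $m$.
Let $X_0$ be the wedge of $r$ copies of $Q$. By Proposition~\ref{prop:Q},
Theorem~\ref{thm:open} applies to $X_0$ and gives an integer $c$. Choose $\rho$ as
in Proposition~\ref{prop:rho} for this $c$. We write $X_\rho$ for a realization of
$M_\rho$ provided by Theorem~\ref{thm:open}.
\end{defn}

\section{Computing the monodromy}\label{sec:monodromy}

It remains to recover $H$ from $X_\rho$. We begin with some generalities.

\begin{defn}[\textbf{Monodromy}]\label{def:mon}
Let a group $\Gamma$ act on a field $K$ of characteristic zero, and let $V$ be a
finite dimensional semilinear representation. A \emph{tensor construction} on $V$
is a finite direct sum of spaces $V^{\otimes a}\otimes(V^\vee)^{\otimes b}$. We let
$\Mon(V,\Gamma)\subseteq\Gl(V)$ be the algebraic group over $K$ which stabilizes
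every $\Gamma$-stable subspace of every tensor construction. For a dualizable
spectrum $X$, we put $\Mon(X)=\Mon(V(X),\G)$.
\end{defn}

\begin{rem}\label{rem:tannaka}
The subquotients of tensor constructions on $V$ form a Tannakian category
$\langle V\rangle$ over $K^\Gamma$, and $\Mon(V,\Gamma)$ is the automorphism group of
its forgetful fiber functor. In particular, this group acts on every object $V'$ of
$\langle V\rangle$, compatibly with all equivariant maps, and
$\Mon(V,\Gamma)\to\Mon(V',\Gamma)$ is surjective; see \cite{Del} and
\cite[\S3.2]{Andre}. By passing to exterior powers, one may replace subspaces by
lines in the definition.
\end{rem}

\begin{lem}\label{lem:finite}
Let $K'$ be a finite extension of $K$, with a compatible action of a subgroup
$\Gamma'\subseteq\Gamma$ of finite index. Then $\Mon(V\otimes K',\Gamma')$ and
$\Mon(V,\Gamma)_{K'}$ have the same identity component.
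\end{lem}

\begin{proof}
The first group is contained in the second by definition. The coinduced ring
$B=\Map_{\Gamma'}(\Gamma,K')$ is a finite \'etale $K$-algebra with a semilinear
action of $\Gamma$. The group $G=\Mon(V\oplus B,\Gamma)$ acts on $B$ by algebra
automorphisms, so $G^\circ$ acts trivially on $B$. Let $T$ be a tensor construction
on $V$. A $\Gamma'$-stable subspace $S\subseteq T\otimes K'$ coinduces to a
$\Gamma$-stable $B$-submodule $\widetilde S\subseteq T\otimes B$. Then $\Lie G$ acts
$B$-linearly on $T\otimes B$ and preserves $\widetilde S$, so it preserves
$\widetilde S\otimes_BK'=S$. Since $\Lie G$ surjects onto $\Lie\Mon(V,\Gamma)$, the
group $\Mon(V,\Gamma)^\circ_{K'}$ preserves $S$.
\end{proof}

Until the final example we assume $n\geq2$. Let $D$ be the ring classifying
Drinfeld structures of level $p$ on the universal deformation. Drinfeld \cite{Dri}
shows that $D$ is a regular local ring with residue field $k$, finite and flat over
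$\E_0$, and that the coordinates $x_1,\dots,x_n$ of the universal basis form a
regular system of parameters. After inverting $p$, the ring $D$ becomes \'etale over
$\E_0$ and the $x_i$ become units. There is a $U$-equivariant map $R\to D$ sending
$z_1$ to $x_1$ and $z_2$ to $x_2$. Put
\[
Y_D=Y\times_{\Spec P}\Spec D,\qquad J=\mm_D\cO_{Y_D}.
\]

\begin{lem}\label{lem:regular}
The scheme $Y_D$ is regular and integral, and its generic fiber over $\E_0$ is the
spectrum of a finite extension $F'$ of $F$. The ideal $J$ cuts out $C$, and each
$J^i/J^{i+1}$ is a vector bundle on $C$.
\end{lem}

\begin{proof}
The charts $y_1\neq0$ and $y_2\neq0$ cover $Y_D$. By symmetry we treat only the
first, whose coordinate ring is
\begin{equation}\label{eq:chart}
D[t,w]/(x_2-x_1t^\ell,\ w^\ell-\alpha-\beta t^\ell).
\end{equation}
In the regular ring $D[t,w]$, of dimension $n+2$, the two relations together with
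$x_1,x_3,\dots,x_n$ are $n+1$ elements cutting out a smooth curve over $k$. So they
form part of a regular system of parameters at each closed point of that curve. By
properness, every closed point of $Y_D$ lies on $C$. Thus $Y_D$ is regular and $J$
is locally generated by a regular sequence. Since $C$ is connected, so is $Y_D$.
Finally, $Y_D$ is finite and flat over the blow-up of $\Spec D$ along $(x_1,x_2)$,
which gives the claim about the generic fiber.
\end{proof}

Choose a point $\tilde o$ of $\widetilde C$ above $o$. Pull the covers
$\widetilde Y_i$ back to $D$. Let $\cR$ be the inverse limit of their rings of global
functions, and let $\Lambda$ be the completed local ring at $\tilde o$. At $o$ we
have $t=0$ and $w=1$, so \eqref{eq:chart} and Hensel's lemma give
\begin{equation}\label{eq:Lambda}
\Lambda=(\Zb\mathbin{\widehat\otimes}_{\W}D)[[t]]/(x_2-x_1t^\ell),
\end{equation}
where $\W$ denotes the Witt vectors of $k$. This is a regular local ring, and its
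fraction field $\Omega$ contains both $F'$ and $\Qb$. The group $U$ fixes
$\tilde o$, so it acts continuously on $\Lambda$. The group $\Phi$ acts on $\cR$,
though not on $\Lambda$.

\begin{rem}\label{rem:injective}
The map $\cR\to\Lambda$ is injective. Indeed, $J$ and $\mm_P\cO_{Y_D}$ define the
same topology, so a nonzero element of $\cR$ has a nonzero leading term in
$H^0(\widetilde C,J^i/J^{i+1})$ for some $i$. This term is a section of a vector
bundle on a smooth connected finite cover of $C$. It therefore has nonzero image in
the completed stalk $J^i\Lambda/J^{i+1}\Lambda$.
\end{rem}

The following lemma is where we use that the stabilizer group has large orbits.

\begin{lem}\label{lem:constants}
Every $U$-invariant element of $\Omega$ is algebraic over $\Qb$.
\end{lem}

\begin{proof}
Gross and Hopkins \cite{GH} construct an \'etale $\Sn$-equivariant map from the rigid
generic fiber of Lubin--Tate space to $\PP^{n-1}$. The action on the target is
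through a linear representation inducing an isomorphism
$\Lie\Sn\otimes\Qb\cong\mathfrak{gl}_n$. Let $\mathcal{X}$ be the rigid generic fiber
of $\Lambda$. Since $x_1$ and $x_2$ are units on $\mathcal{X}$, formula
\eqref{eq:Lambda} shows that $\mathcal{X}$ is \'etale over Lubin--Tate space. So we
have a $U$-equivariant \'etale map $\pi\colon\mathcal{X}\to\PP^{n-1}$.

Let $h=h_1/h_2$ be invariant, with $h_i\in\Lambda$. Choose a point $x$ of
$\mathcal{X}$, with values in a finite extension of $\Qb$, at which $h_2(x)\neq0$. The
analytic function $\phi=h_1-h(x)h_2$ vanishes on the orbit $Ux$. Use $\pi$ to identify
a small polydisc around $x$ with one around $\pi(x)$. By continuity, $gx$ lies in this
polydisc for $g$ near the identity.

Choose $\partial_1,\dots,\partial_{n-1}$ in $\Lie U$ whose values at $\pi(x)$ form a
basis of the tangent space. Then
\[
(\tau_1,\dots,\tau_{n-1})\longmapsto
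\exp(\tau_1\partial_1+\dots+\tau_{n-1}\partial_{n-1})\,\pi(x)
\]
is an analytic isomorphism near the origin. In these coordinates $\phi$ is a convergent
power series vanishing on an open subgroup of $\Z_p^{n-1}$, so it is zero.

Let $\chi$ be the minimal polynomial of $h(x)$ over $\Qb$. The element
$h_2^{\deg\chi}\chi(h)$ of $\Lambda[1/p]$ is a multiple of $\phi$ near $x$, so it
vanishes in the completed local ring at $x$. That ring is the completion of the
Noetherian domain $\Lambda[1/p]$ at a maximal ideal \cite[Lem.~7.1.9]{dJ}. Hence
$\chi(h)=0$.
\end{proof}

Let $V_\rho$ be the fiber of $\cV_\rho$ at the generic point of $Y_D$. It is a
semilinear representation of $U$ over $F'$. The definition of $\cV_\rho$ gives an
isomorphism
\begin{equation}\label{eq:trivial}
V_\rho\otimes_{F'}\Omega\cong\Omega^r
\end{equation}
which is equivariant for the coordinatewise action of $U$ on the right.

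\begin{prop}\label{prop:mon}
The isomorphism \eqref{eq:trivial} identifies $\Mon(V_\rho,U)_\Omega$ with $H_\Omega$.
\end{prop}

\begin{proof}
By Chevalley's theorem, $H$ is the stabilizer of a line in a tensor construction on
$\Q_p^r$. This line is preserved by $\rho$, so it defines a $U$-stable line in the
corresponding tensor construction on $V_\rho$. Hence
$\Mon(V_\rho,U)_\Omega\subseteq H_\Omega$.

For the other inclusion, consider a $U$-stable line in a tensor construction
$T(V_\rho)$. We must show that $H$ preserves it. By Lemma~\ref{lem:regular}, after
clearing denominators the line is spanned by a global section $s$ of $T(\cV_\rho)$ on
$Y_D$. We regard $s$ as a vector with entries in $\cR$ satisfying
\[
\gamma(s)=\rho(\gamma)^{-1}s\qquad(\gamma\in\Phi).
\]
By Remark~\ref{rem:injective} we may also regard its entries as elements of $\Omega$.
Since the line is $U$-stable, the ratios of these entries are $U$-invariant. By
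Lemma~\ref{lem:constants}, they are algebraic over $\Qb$. So the homogeneous
polynomials over $\Qb$ that vanish at $s$ define a single closed point $\Sigma$ of the
projective space of $T(\Qb^r)$.

Let $\chi$ be one of these polynomials. The equation $\chi(s)=0$ holds in $\cR[1/p]$,
on which $\Phi$ acts $\Qb$-linearly. Applying $\gamma\in\Phi$ gives
$\chi(\rho(\gamma)^{-1}s)=0$. Thus $\rho(\Phi)$ preserves $\Sigma$. By Zariski density,
so does $H_{\Qb}$. As $H$ is geometrically connected, it fixes each of the finitely
many geometric points of $\Sigma$, and our line is one of them.
\end{proof}

We can now assemble the pieces.

\begin{thm}\label{thm:main}
Let $p$ be any prime, let $n\geq 2$, and let $H$ be a connected linear algebraic group
over $\Q_p$. There is a dualizable $\Kn$-local spectrum $X$, with $\E_*X$ free and in
even degrees, such that $\Mon(X)^\circ$ surjects onto $H$ after an extension of
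scalars.

Moreover, there is a dualizable spectrum $X'$ with $\Mon(X')^\circ$ commutative such
that, for any given $j\geq2$, we may choose $X$ with
$X\smsh S/p^{2j}\simeq X'\smsh S/p^{2j}$.
\end{thm}

\begin{proof}
Choose an embedding $H\subseteq\Gl_{r-1}\subseteq\Gl_r$ and an integer
$m>\max(2,\dim H)$. Let $X=X_\rho$ be the spectrum of Definition~\ref{def:X}. By
Remark~\ref{rem:descent}, it is dualizable, and $\E_*X$ is free and in even degrees.
There are $U$-equivariant surjections
\[
\E_0X\otimes_{\E_0}F'\longr M_\rho\otimes_{\E_0}F'\longr
L\otimes_{\E_0}N_\rho\otimes_PF'\longr L'\otimes_{F'}V_\rho,
\]
where $L'$ is the generic fiber of $L\otimes\cO_{Y_D}(\ell-1)$. The first is from
Remark~\ref{rem:descent}. The second is induced by $z_1R\to D\to F'$, and is onto
because $x_1\neq0$. The third is evaluation of sections. It is onto because the
generic point of $Y_D$ maps into the open subscheme $z_1\neq0$ of $Y$, which is
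finite over $\Spec P[1/z_1]$.

By our choice of embedding, $V_\rho$ has a trivial summand of rank one. So $L'$, and
therefore $V_\rho$, belongs to $\langle V(X)\otimes_FF'\rangle$. By
Remark~\ref{rem:tannaka} and Proposition~\ref{prop:mon}, the group
$\Mon(V(X)\otimes F',U)_\Omega$ surjects onto $H_\Omega$. Since $H$ is connected, the
identity component surjects as well, and this component is $\Mon(X)^\circ_\Omega$ by
Lemma~\ref{lem:finite}.

Let $X'=\E^{hU}\smsh X_0$, which does not depend on $j$. Theorem~\ref{thm:open} gives
the equivalence modulo $q^j$. As a representation of $U$, the space $V(X')$ is a sum
of copies of $V(Q)$. By Proposition~\ref{prop:Q}, it is thus a sum of equivariant
cyclic modules over the finite \'etale algebra $R\otimes F$. The group
$\Mon(V(X')\oplus(R\otimes F),U)^\circ$ acts trivially on this algebra, so it acts on
each cyclic summand through the units of the algebra. Hence it is commutative, and
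so is $\Mon(X')^\circ$ by Lemma~\ref{lem:finite}.
\end{proof}

This settles the question of generation raised in the introduction.

\begin{cor}\label{cor:generation}
Let $n\geq2$ and $r\geq1$. Let $\cD_r\subseteq\cD$ be the smallest thick subcategory
which is closed under duals and smash products and which contains
\begin{enumerate}
\item every $\Kn$-local spectrum $X$ with $\dim_{\Kn_*}\Kn_*X\leq r$;
\item every dualizable spectrum whose Morava module is $p$-power torsion;
\item every Tate twist; and
\item the $\Kn$-localization of the Thom spectrum of every virtual complex vector
bundle over a $\pi$-finite space.
\end{enumerate}
Then $\cD_r\neq\cD$.
\end{cor}

\begin{proof}
For a semilinear representation $V$ of $\G$ over $F$, let $\mu(V)$ be the largest
dimension of a nonabelian simple composition factor of
$\Lie\Mon(V,\G)\otimes\bar F$, or zero if there is none. By Remark~\ref{rem:tannaka},
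$\mu(V')\leq\mu(V)$ for $V'\in\langle V\rangle$. The monodromy group of $V_1\oplus V_2$
is a subgroup of the product of the two monodromy groups which surjects onto each
factor, so $\mu(V_1\oplus V_2)=\max(\mu(V_1),\mu(V_2))$. An extension of $V_1$ by $V_2$
has the same value of $\mu$, since its monodromy group surjects onto that of the sum
with unipotent kernel.

The functor $X\mapsto\E_*X\otimes F$ on $\cD$ is homological and symmetric monoidal, and
a shift of degree by two tensors with a representation of rank one. So for each $d$,
the spectra with $\mu(V(X))\leq d$ form a thick subcategory closed under duals and smash
products. By Theorem~\ref{thm:main}, applied to a large special linear group, this
subcategory is proper. We check that it contains the listed spectra when
$d=\max(r^2,n^2)$.

In case (1) we have $\dim V(X)\leq r$, and in case (2) we have $V(X)=0$. In case (3),
the Morava module of $(\E\smsh W)^{h\G}$ is $\E_*W$ with the diagonal action
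\cite[\S2]{BBGS}. Up to twists of rank one, $V(X)$ is therefore a sum of
representations $F\otimes_{\Z_p}\pi_iW$. By Chevalley's theorem, the monodromy group of
such a summand lies in the Zariski closure of the image of $\G$ in
$\Gl(\pi_iW\otimes\Q)$. The derived Lie algebra of this closure is the image of
$[\Lie\G,\Lie\G]$ by \cite[Cor.~7.9]{Borel}, so it has dimension less than $n^2$.

In case (4), let $B$ be the base. By \cite[\S\S4.7--4.8]{Lurie}, which extends
\cite{HKR}, the ring $\E^*B$ is finitely generated over $\E^*$, and $\E^*B\otimes F$ is
even and finite \'etale. By the Thom isomorphism, the dual of $V(X)$ is an equivariant
free module of rank one over $\E^0B\otimes F$. As in the proof of
Theorem~\ref{thm:main}, $\Mon(X)^\circ$ is commutative.
\end{proof}

\begin{example}
At height one we have $F=\Q_p$, and $\G=\Z_p^\times$ acts trivially on $F$. So $\Mon(X)$
is the Zariski closure of the Adams operations on $V(X)$, and it is commutative. Thus
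the hypothesis $n\geq2$ in Theorem~\ref{thm:main} is necessary. The spectra $X_\rho$
still exist at height one, since Sections~\ref{sec:realization}
and~\ref{sec:construction} made no assumption on $n$. What fails is
Lemma~\ref{lem:regular}. The curve $C$ can be seen from the generic fiber only when the
formal group has two independent points of order $p$.
\end{example}

\end{document}
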